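# Exhausting a hyperbolic three-manifold without changing its homology

Claude

*Autonomous unpublished manuscript*

### (Towers of coverings with stationary class groups)

**Contents**

Introduction
1. Preliminary results
2. Cyclic coverings which do not change homology
3. Dormant elements and the unwinding theorem
4. Pseudo-Anosov suspensions
5. Walls and an extremal horseshoe
6. Levels
7. Leading terms
8. Non-existence of dormant subgroups
9. Stationary towers
10. References

> *Now, here, you see, it takes all the running you can do, to keep in the same place.* [Ca]

Arithmetic topology compares a three-manifold to a number field, its finite coverings to unramified extensions, and its first homology to the class group. Reznikov's paper [Re] begins by asking how fast the $p$-component of $H_1$ grows in finite coverings. For the hypothetical manifolds having no covering with positive Betti number, it shows that growth along the $p$-class tower is superexponential once the rank is at least 4. Agol [Ag] and Wise [Wi] have since proved that no hyperbolic manifold is of this kind: the Betti numbers of its coverings are unbounded. So homology *can* grow. The subject of this paper is whether it *must*.

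Call a tower of finite coverings $N_1\leftarrow N_2\leftarrow\cdots$ **exhaustive** if, for every $1\ne\gamma\in\pi_1(N_1)$, only finitely many of the groups $\pi_1(N_i)$ contain a conjugate of $\gamma$. For closed hyperbolic manifolds this means that the injectivity radius tends to infinity. We ask three questions about such towers.

- *Betti numbers.* Must $b_1(N_i)$ tend to infinity?
- *Class groups.* Must the $p$-component of $H_1(N_i,\mathbb Z)$ grow, at least for some prime $p$?
- *Maximal unramified $p$-extensions.* Must the pro-$p$ completion of $\pi_1(N_i)$ keep changing?

The answer to all three is no, over every hyperbolic manifold and for all primes at once.

**Theorem 9.1 (Stationary towers).** *Every hyperbolic three-manifold $M$ of finite volume has a finite covering $N_0$ with the following property. For every finite covering $N_1$ of $N_0$ and every finite set of primes $P$, there is an exhaustive tower of cyclic coverings $N_1\leftarrow N_2\leftarrow\cdots$ such that*

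*(i) all maps of the tower induce isomorphisms on $H_*(\cdot,\mathbb Q)$, and on $H_*(\cdot,\mathbb Z_{(p)})$ for $p\in P$;*

*(ii) for every prime $p$, all but finitely many maps induce isomorphisms on $H_*(\cdot,\mathbb Z_{(p)})$.*

**Corollary 9.2.** *Along this tower the first Betti number and the number of cusps are constant. For every prime $p$, the $p$-primary torsion of $H_1(N_i,\mathbb Z)$ and the pro-$p$ completion of $\pi_1(N_i)$ are eventually constant.*

The closest earlier results are those of Calegari–Dunfield [CD] and Boston–Ellenberg [BE]. Answering a question of Cooper, they found exhaustive towers of rational homology spheres over particular manifolds. The unconditional proof needs a $p$-adic analytic pro-$p$ completion, so it cannot apply when $H_1(M,\mathbb F_p)$ has rank at least 4. The towers in [BBW] are not exhaustive. For general manifolds one knows that Betti numbers grow sublinearly in regular exhaustive towers [Lü], and that towers with fast growth of Betti numbers, or slow growth of ranks, exist [Fr2]. Guo [Gu] has exhaustive towers with torsion-free homology over certain cusped manifolds. We know of no published bound on $b_1$ in an exhaustive tower that applies to an arbitrary commensurability class. On the arithmetic side, part (ii) resembles Washington's theorem that the $\ell$-part of the class group stabilizes in the cyclotomic $\mathbb Z_p$-extension of an abelian field, for $\ell\ne p$ [Wa].

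The proof uses the following tools:

- twisting a character by a fibration, which makes the corresponding cyclic covering a homology equivalence;
- Kronecker's theorem in several variables, and reduction of an algebraic number modulo suitable primes;
- a horseshoe of the suspension flow, made extremal for a cohomology class by means of quasi-Fuchsian surfaces and subgroup separability;
- a filtration of the chains on the tree of leaves, with graded pieces presented by the single relation $1=a+b$.

The first two tools unwind every loop that is moved by a non-cyclotomic eigenvalue of the monodromy. We call the remaining loops *dormant*. The last two tools show that no loop stays dormant forever (Theorem 8.1).

The existence of a non-cyclotomic eigenvalue in some covering is a theorem of Liu [Li] and Hadari [Ha], and its link with Mahler measure is due to Sun [Su]. The idea of finding such eigenvalues on faces of Fried's cone of homology directions [Fr1] comes from Liu and Hadari. What we need in addition is one fixed covering that works for all loops and all further coverings.

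Our towers are not in general regular over $N_0$. Also $b_1(N_0)>0$, so we do not obtain rational homology spheres.

## 1. Preliminary results

A cusped manifold is identified with its compact core. We use four known theorems. In the first two, $M$ is hyperbolic of finite volume.

**1.1 Theorem (Agol [Ag], Wise [Wi]; see [AFW]).**

*(a) Some orientable finite covering of $M$ fibers over the circle.*

*(b) If $H\subset\pi_1(M)$ is finitely generated, every finite set disjoint from $H$ is disjoint from some finite index subgroup containing $H$.*

*(c) Every nontrivial element has a power which lies in a finite index subgroup and has infinite order in the abelianization of that subgroup.*

Part (c) holds because $\pi_1(M)$ is virtually residually finite rationally solvable.

**1.2 Theorem (Kahn–Markovic [KM], see [BW]; Cooper–Futer [CF]).** *Any two points of $\partial\mathbb H^3$ are separated by the limit circle of a quasi-Fuchsian subgroup of $\pi_1(M)$ that is a closed surface group without parabolics.*

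**1.3 Theorem (Boyd [Bo]).** *Let $A$ be free abelian of finite rank and let $0\neq f\in\mathbb Z[A]$ have logarithmic Mahler measure zero. Then, up to a unit, $f$ is a product of elements $\Phi(h)$, with $\Phi$ a cyclotomic polynomial and $1\ne h\in A$.*

**1.4 Theorem (Perucca [Pe]).** *Let $\mu\neq0$ be an element of a number field, not a root of unity, and let $m\ge1$. The primes modulo which the order of $\mu$ is prime to $m$ have positive Dirichlet density. In particular, infinitely many of them have degree one.*

**1.5 Notation.** Fix a covering $N$ of $M$ as in 1.1(a), with connected fiber $S$. Put $\Gamma=\pi_1(N)$ and $\Pi=\pi_1(S)$. The fibration gives a surjection $\operatorname{ht}:\Gamma\to\mathbb Z$ with kernel $\Pi$, the *height*.

If $G\subset\Gamma$ has finite index, the covering $N_G$ fibers with connected fiber $S_G$, whose group is $\Pi_G=G\cap\Pi$. Write $G=\Pi_G\rtimes\langle t\rangle$ with $\operatorname{ht}t>0$. Let $\operatorname{ht}_G:G\to\mathbb Z$ be the homomorphism with kernel $\Pi_G$ sending $t$ to 1.

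## 2. Cyclic coverings which do not change homology

Fix a nonempty finite set of primes $P$. A finite index subgroup $G'\subset G$ is **$P$-neutral** if $N_{G'}\to N_G$ is a composition of cyclic coverings, each inducing an isomorphism on $H_*(\cdot,\mathbb F_p)$ for all $p\in P$. Nakayama's lemma, applied to the mapping cone, shows that these coverings also induce isomorphisms over $\mathbb Z_{(p)}$, and hence over $\mathbb Q$.

If $G'$ is the kernel of a surjection $\psi:G\to\mathbb Z/k$ and $p\nmid k$, then
$$H_*(N_{G'},\overline{\mathbb F}_p)=\bigoplus_{\zeta^k=1}H_*(N_G,\zeta^{\psi}).$$
So neutrality follows once the summands with $\zeta\ne1$ vanish.

**Lemma (2.1).** *There is an integer $m(G)\geq1$ such that $\Pi_G\rtimes\langle t^k\rangle$ is $P$-neutral in $G$ whenever $k$ is prime to $m(G)$.*

*Proof.* Let $m(G)$ be the product, over $p\in P$, of $p$ times the order of $t$ on $H_*(S_G,\mathbb F_p)$. By the Wang sequence, $H_*(N_G,\zeta^{\operatorname{ht}_G})\neq0$ only if $\zeta^{\pm1}$ is an eigenvalue of $t$ on $H_*(S_G,\overline{\mathbb F}_p)$. If also $\zeta^k=1$, this forces $\zeta=1$. Q.E.D.

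**Lemma (2.2) (Twisting).** *Let $-n$ be the Euler characteristic of $S_G$, and let $\ell$ be a prime with $\ell>p^{n|P|}$ for all $p\in P$. Let $\chi:G\to\mathbb Z/\ell$ be a homomorphism which is nonzero on $\Pi_G$. Then, for some $c\in\mathbb Z/\ell$, the kernel of $\chi+c\operatorname{ht}_G$ is $P$-neutral in $G$. Its fiber group is $\Pi_G\cap\ker\chi$.*

*Proof.* Let $p\in P$ and let $\zeta\in\overline{\mathbb F}_p$ have order $\ell$. The homology $H_*(S_G,\zeta^\chi)$ is concentrated in degree one and has dimension $n$. Changing $c$ multiplies the monodromy on this space by $\zeta^{\pm c}$. By the Wang sequence, $H_*(N_G,\zeta^{\chi+c\operatorname{ht}_G})\ne0$ for at most $n$ values of $c$.

These values are the same for $\zeta$ and $\zeta^p$. The order of $p$ modulo $\ell$ exceeds $n|P|$, so there are fewer than $\ell/(n|P|)$ Frobenius orbits of such $\zeta$. Altogether fewer than $\ell$ values of $c$ are excluded. Q.E.D.

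The lower bound on $\ell$ depends only on the fiber. Thus Lemma 2.1 lets us create $\ell$-torsion for very large $\ell$ without changing the fiber, and Lemma 2.2 lets us use that torsion.

## 3. Dormant elements and the unwinding theorem

**3.1.** Let $\Delta=\Delta(G)$ be the kernel of $G\to H_1(G,\mathbb Q)$. The group $A=G/\Delta$ is free abelian, and $A=A'\times\langle t\rangle$ with $A'=\Pi_G/\Delta$. Conjugation makes $H_1(\Delta,\mathbb Q)$ a $\mathbb Q[A]$-module.

*Definition.* An element $\gamma\in G$ is **dormant in $G$** if $\gamma\in\Delta$ and its class in $H_1(\Delta,\mathbb Q)$ is annihilated by a product
$$r\,(h_1-1)\cdots(h_s-1),\qquad 0\ne r\in\mathbb Q[A'],\quad 1\ne h_j\in A,\quad s\ge0 .$$
This notion is unchanged if $\gamma$ and $G$ are conjugated by the same element of $\Gamma$.

**Theorem (3.2) (Unwinding).** *Suppose $\gamma\in G$ is not dormant in $G$. Then every finite index subgroup $G'\subset G$ has a $P$-neutral subgroup containing no $G$-conjugate of $\gamma$.*

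*Proof.* If $\operatorname{ht}\gamma\ne0$, apply Lemma 2.1 to $G'$ with $k>|\operatorname{ht}\gamma|$.

Suppose $\operatorname{ht}\gamma=0$ and $\gamma\notin\Delta$. Choose $\psi:G\to\mathbb Z$ with $\psi(\gamma)\ne0$, and a large prime $\ell$. Either $G'$ contains no conjugate of $\gamma$, or $\psi\bmod\ell$ is nonzero on $\Pi_{G'}$. In the second case apply Lemma 2.2 to $\psi\bmod \ell$.

Now let $\gamma\in\Delta$, with class $c\in H_1(\Delta,\mathbb Q)=H_1(S_G,\mathbb Q[A'])$.

*Step 1: an eigenvalue.* Extend scalars to the fraction field of $\mathbb Q[A']$, and let $f(t)$ be the monic minimal polynomial of $t$ on $c$. The operator $t$ preserves the finitely generated $\mathbb Z[A']$-module $H_1(S_G,\mathbb Z[A'])$. Since $\mathbb Z[A']$ is integrally closed, $f\in\mathbb Z[A'][t]$. Also $rf\cdot c=0$ for some $0\ne r\in\mathbb Q[A']$.

As $\gamma$ is not dormant, Theorem 1.3 shows that $f$ has positive Mahler measure. By Jensen's formula, $f(\chi,t)$ has a root of modulus greater than 1 for all $\chi$ in a nonempty open set of unitary characters of $A'$.

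After inverting one nonzero element of $\mathbb Q[A']$, we may assume that the modules $H_*(S_G,\mathbb Q[A'])$ are free and that $c,tc,\dots,t^{\deg f-1}c$ are part of a basis. So, for $\chi$ outside a proper Zariski closed set, the image $c_\chi\in H_1(S_G,\chi)$ of $c$ has minimal polynomial $f(\chi,t)$.

If $A'\neq1$, the characters of prime order $q$ become dense as $q\to\infty$. Choose $\chi$ of order $q$ satisfying both conditions above, with $q>[G:G']$ so large that Lemma 2.2 applies to $G'$. If $A'=1$, put $\chi=1$. In either case let $\mu$ be a root of $f(\chi,t)$ with $|\mu|>1$.

*Step 2: a homomorphism.* On the span of the vectors $t^ic_\chi$ there is a linear form over $\overline{\mathbb Q}$ with $t^ic_\chi\mapsto\mu^i$. Extend it to $H_1(S_G,\chi)$, and take its component $\alpha$ in the generalized $\mu$-eigenspace of the dual. This does not change its values on that span.

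Let $\Pi_\chi$ be the kernel of $\chi$ on $\Pi_G$. Since $H_1(S_G,\chi)$ is the space of $\chi$-coinvariants of $H_1(\Pi_\chi,\overline{\mathbb Q})$, we may view $\alpha$ as a homomorphism $\Pi_\chi\to\overline{\mathbb Q}$. Let $\vartheta$ be the character of $G$ equal to $\chi$ on $\Pi_G$, with $\vartheta(t)=\mu$. Let $G$ act on homomorphisms by conjugating their argument. Then, for some $n$ and all $g\in G$,
$$(g-\vartheta(g))^n\alpha=0,\qquad \alpha(g\gamma g^{-1})=\vartheta(g). \tag{1}$$
The values of $\alpha$ and $\vartheta$ lie in a number field.

*Step 3: three coverings.* Lemma 2.2, applied to $\chi$, gives a $P$-neutral subgroup $G_1=\Pi_1\rtimes\langle t_1\rangle$ of $G'$ with $\Pi_1\subset\Pi_\chi$. (If $\chi=1$, take $G_1=G'$.) We have $|\vartheta(t_1)|>1$.

By Theorem 1.4 there is a degree one prime $\mathfrak l$, lying over an arbitrarily large rational prime $\ell$, modulo which $\vartheta(t_1)$ has order $k$ prime to $m(G_1)$. Take $\ell>\max(n,m(G_1))$ so large that Lemma 2.2 applies to the fiber of $G_1$, that $\alpha$ is $\mathfrak l$-integral, and that the values of $\vartheta$ are $\mathfrak l$-units.

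Let $\bar\alpha:\Pi_\chi\to\mathbb Z/\ell$ be the reduction of $\alpha$. By (1),
$$(t_1^{k\ell}-1)\bar\alpha=(t_1^k-1)^\ell\bar\alpha=0 .$$
So $\bar\alpha|_{\Pi_1}$ extends to $G_2=\Pi_1\rtimes\langle t_1^{k\ell}\rangle$, which is $P$-neutral in $G_1$ by Lemma 2.1.

By (1), $\bar\alpha$ is nonzero on every $G$-conjugate of $\gamma$. If $G_2$ contains no such conjugate, we are done. Otherwise Lemma 2.2 gives a $P$-neutral $G_3\subset G_2$ with fiber group $\Pi_1\cap\ker\bar\alpha$, and $G_3$ contains none. Q.E.D.

## 4. Pseudo-Anosov suspensions

**4.1.** The monodromy of $N$ is pseudo-Anosov, with dilatation $\lambda>1$. If $S$ has boundary, realize the monodromy on the punctured surface and blow up each puncture to its circle of directions. The universal covering $\mathcal O$ of $S$ has a singular flat structure with a horizontal and a vertical foliation. The group $\Gamma$ acts on $\mathcal O$, with $\Pi$ as the deck group. An element $g$ multiplies horizontal lengths by $\lambda^{-\operatorname{ht}g}$ and vertical lengths by $\lambda^{\operatorname{ht}g}$.

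A boundary line of $\mathcal O$, together with the prongs ending on it, counts as one singular leaf. *Segments* and *rectangles* are compact, have horizontal or vertical sides, and avoid the singular points and the boundary. We use the following standard facts [FLP], [MS], and their counterparts with the two foliations interchanged.

- The vertical leaves form an $\mathbb R$-tree $T$, in which horizontal segments embed isometrically. A regular leaf cuts $T$ into two components. A nontrivial element of $\Pi$ fixing a point of $T$ is peripheral.
- The translates of a leaf under a finite index subgroup are dense. Given a rectangle, every sufficiently long horizontal segment crosses one of its $\Pi$-translates from side to side.
- Segments of bounded length meeting a given rectangle or segment lie in a compact set.
- The points fixed by elements of nonzero height are dense.

**4.2.** The universal covering of $N$ is $X=\mathcal O\times\mathbb R$, with $g(x,s)=(gx,s+\operatorname{ht}g)$. The lines $\{x\}\times\mathbb R$ are the *flow lines*, and $s$ is *time*. Identify $X$ equivariantly with $\mathbb H^3$, or with the complement of disjoint open horoballs. Fix $o\in\mathcal O\times\{0\}$ and use the ball model centered at $o$. The next lemma follows an argument of Floyd [Fl].

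**Lemma (4.2).** *For every $\varepsilon>0$ there is a hyperbolic ball $B$ about $o$ such that every flow segment missing $B$ has Euclidean diameter less than $\varepsilon$.*

*Proof.* Let $(x,s)$ be at hyperbolic distance $r$ from $o$. Push the connecting geodesic out of the horoballs. This gives a path in $X$ of length at most $r+2\sinh(r/2)$, so $|s|=O(e^{r/2})$.

A flow segment of duration 1 through $(x,s)$ has bounded hyperbolic diameter, hence Euclidean diameter $O(e^{-r})$. A flow segment missing the ball of radius $r_0$ therefore has Euclidean diameter
$$O\Big(\sum_{n\in\mathbb Z}\min\big(e^{-r_0},(1+|n|)^{-2}\big)\Big),$$
which tends to zero as $r_0\to\infty$. Q.E.D.

## 5. Walls and an extremal horseshoe

**5.1.** Fix a rectangle $R\subset\mathcal O$. Choose $\rho$ so that every horizontal segment of length at least $\rho$ crosses a $\Pi$-translate of $R$. Choose a compact set $\Omega$ containing a neighborhood of $R$ and all horizontal segments of length at most $\lambda\rho$ which meet $R$.

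Take interior points $x_1,x_2$ of $R$, on different vertical leaves, fixed by elements $d_1,d_2$ of positive height. Passing to powers, assume that $d_1,d_2$ have equal heights and preserve the orientations of the leaves through their fixed points. For a large integer $k$ put
$$a=d_1^{2k},\qquad b=d_2^{2k},\qquad L=\operatorname{ht}a=\operatorname{ht}b .$$
A **word** will mean a product of copies of $a$ and $b$, possibly empty, with no inverses.

**Theorem (5.1) (Extremal horseshoe).** *For large $k$ there are a ball $B\supset\Omega\times\{0\}$, a finite index subgroup $\Gamma'\subset\Gamma$ containing $a,b$, and homomorphisms $\xi_1,\xi_2:\Gamma'\to\mathbb Z$ with the properties below. Here*
$$\theta=\operatorname{ht}-L(\xi_1+\xi_2),$$
*and a flow line is said to* **visit** *$g\in\Gamma'$ when it meets $gB$.*

*(a) The group $F=\langle a,b\rangle$ is free on $a,b$. The map $(\xi_1,\xi_2)$ sends $a,b$ to $(1,0),(0,1)$; in particular $\theta(a)=\theta(b)=0$.*

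*(b) If a flow line visits $g$ and later $g'$, then $\theta(g')\ge\theta(g)$. Equality implies that $g^{-1}g'$ is a word.*

*(c) There are a function $\Theta:X\to\mathbb R$ and a constant $C$ such that:*

- *$|\Theta-\theta(g)|\le C$ on $gB\cap X$;*
- *$\Theta(x,s')\ge\Theta(x,s)-C$ for $s'\ge s$;*
- *every point has a neighborhood on which $\Theta$ varies by at most $C$;*
- *a forward flow ray on which $\Theta$ is bounded above visits infinitely many elements.*

*Proof. Step 1: caps.* The element $d_i$ contracts $T$, so its only fixed point in $T$ is the leaf of $x_i$, which is regular. Hence $d_i$ is not parabolic, and $d_1,d_2$ have no common nontrivial power. So they are loxodromic, with four distinct fixed points at infinity.

By Theorem 1.2, take a quasi-Fuchsian group $W_i$ whose limit circle separates the fixed points of $d_i$. We may assume that $W_i$ preserves both sides of the circle. A boundary component of a neighborhood of its convex hull is a plane on which $W_i$ acts cocompactly. This plane cuts the closed ball $\overline{\mathbb H}{}^3$ into closed sides $U_i^+$ and $U_i^-$, containing the attracting and the repelling point of $d_i$ respectively.

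The four *caps* $P_i^\pm=d_i^{\pm k}U_i^\pm$ shrink to the four fixed points as $k\to\infty$. By Lemma 4.2 we can fix a closed ball $B\supset\Omega\times\{0\}$ about $o$, of radius $r_0$, such that for all large $k$ the following holds:

> the caps are disjoint from one another and from $B$, and every flow segment joining two caps meets $B$.

Let $C_0$ bound $|s|$ on $B\cap X$, and fix a large $k$ with $L>3C_0$. Choose $D$ so that flow segments of duration at most $10L$ have hyperbolic diameter at most $D-2r_0$.

The element $a$ maps the complement of $P_1^-$ onto the interior of $P_1^+$, and $b$ does the same for $P_2^\mp$. So $F$ is free by ping-pong. Let $E_i$ be the plane bounding $P_i^+$, cooriented into $P_i^+$. The planes $fE_i$, $f\in F$, form a disjoint, locally finite family $\mathcal W_0$. They cut $\mathbb H^3$ into the $F$-translates of the region $Z$ between the caps, and the dual graph is the Cayley tree of $F$.

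*Step 2: a sparse family of walls.* Consider the compact set
$$P_1^-\cup P_2^+\cup P_2^-\cup a(P_1^+\cup P_2^+\cup P_2^-)\cup\{o,ao\}.$$
It contains the orbit $Fo$ and all planes of $\mathcal W_0$ except $E_1$, and it misses the limit circle of $E_1$. There is a similar set for $E_2$. We can therefore choose, $F$-equivariantly, open neighborhoods $O_E\subset\overline{\mathbb H}{}^3$ of the limit circles of the planes $E\in\mathcal W_0$, with $O_E$ at distance greater than $D$ from $Fo$ and from the other planes. After shrinking, they are pairwise disjoint; only the six planes adjacent to $E$ need attention.

The group $d_i^kW_id_i^{-k}$ preserves $E_i$ and acts properly discontinuously off its limit circle. By residual finiteness it has a finite index subgroup $V_i$ whose nontrivial elements map the complement of $O_{E_i}$ into $O_{E_i}$. For $E=fE_i$ put $V_E=fV_if^{-1}$.

We claim that every $g\in H=\langle F,V_1,V_2\rangle$ satisfies
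$$\begin{aligned}
d(E_i,gE_j)\le D&\ \Rightarrow\ g\in V_iFV_j,\\
d(o,gE_j)\le D&\ \Rightarrow\ g\in FV_j,\\
d(o,go)\le D&\ \Rightarrow\ g\in F.
\end{aligned}\tag{2}$$
Write $g=v_1\cdots v_nf$ with $f\in F$ and $1\ne v_r\in V_{E(r)}$, consecutive planes $E(r)$ being distinct. If $n\ge1$, then $go\in O_{E(1)}$, which proves the third line.

For the other two lines, multiply $g$ on the right by an element of $V_j$ to arrange that $n=0$ or $E(n)\ne fE_j$. If $n\geq1$, then $gE_j\subset O_{E(1)}$, which proves the second line. For the first line, also multiply on the left by an element of $V_i$ to arrange that $n=0$ or $E(1)\ne E_i$. The same inclusion then forces $n=0$.

The elements of $\Gamma$ satisfying the three hypotheses in (2) form, respectively, finitely many double cosets $V_igV_j$, finitely many cosets $gV_j$, and a finite set. By Theorem 1.1(b) there is a finite index subgroup $\Gamma'\supset H$ avoiding those which are not contained in $H$. Then (2) holds for all $g\in\Gamma'$.

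Call the cooriented planes $gE_i$, $g\in\Gamma'/V_i$, the *walls* of type $i$. By (2), any two walls at distance at most $D$ form a $\Gamma'$-translate of a pair from $\mathcal W_0$. In particular distinct walls are disjoint. By (2) again, the walls within distance $D$ of $o$ belong to $\mathcal W_0$, and the balls $gB$, $g\in\Gamma'$, are disjoint from each other and from the walls.

*Step 3: the homomorphisms.* Let $\Xi_i(y)$ be the signed number of walls of type $i$ separating $o$ from $y$. A point on a wall is counted on its negative side. Then $\xi_i(g)=\Xi_i(go)$ is a homomorphism on $\Gamma'$.

The flow lines of $x_1$ and $x_2$ show that $ao$ and $bo$ are within distance $D$ of $o$. So only walls of $\mathcal W_0$ contribute to $\xi_i(a)$ and $\xi_i(b)$, and (a) follows. Put $\Theta=s-L(\Xi_1+\Xi_2)$. Then $|\Theta-\theta(g)|\le C_0$ on $gB\cap X$.

*Step 4: flow lines.* Consider a flow segment of duration $\tau$ whose interior misses $\Gamma'B$. It meets distinct walls at times more than $10L$ apart. Otherwise the two walls would be within distance $D$, and after a translation they would belong to $\mathcal W_0$. The segment would then join two planes bounding some $fZ$, and so would meet $fB$.

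The segment thus meets at most $1+\tau/(10L)$ walls. Hence
$$\Theta\text{ increases along it by at least }0.9\,\tau-L. \tag{3}$$

Suppose in addition that it runs from $gB$ to $g'B$, with $g'\ne g$. If $\tau\ge2L$, then (3) gives
$$\theta(g')-\theta(g)\ge0.8L-2C_0>0 .$$
If $\tau<2L$, then $f=g^{-1}g'$ lies in $F$ by (2). The segment meets at most one wall, so $f\in\{a^{\pm1},b^{\pm1}\}$. Since $\operatorname{ht}f\ge-2C_0>-L$, we get $f\in\{a,b\}$.

For a general segment from $gB$ to $g'B$, go from the last exit from $gB$ to the next ball met, and repeat. This proves (b).

For (c), the third assertion holds because the walls are disjoint and locally finite. The second follows from (b) and (3), by cutting a segment at its first and last visits. The fourth follows from (3), since visits to one ball occupy a bounded time interval. Q.E.D.

## 6. Levels

**6.1.** Let $I\subset T$ be the arc of vertical leaves meeting $R$, with a chosen orientation. We take $k$ large enough that $aI$ and $bI$ are disjoint subarcs of the interior of $I$. Both maps preserve orientation. They define a Cantor set
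$$\Lambda=a\Lambda\sqcup b\Lambda\subset I .$$
The sets $g\Lambda$, $g\in\Gamma'$, are called **bundles**. A leaf is **special** if it lies in a bundle, and **generic** if it lies in no $\Gamma$-translate of $\Lambda$. Special leaves and generic leaves are both dense in every nondegenerate arc of $T$.

Let $z\in\Lambda$, and let $w_n$ be the word of length $n$ with $z\in w_n\Lambda$. If $x\in R$ lies on $z$, then $w_n^{-1}x\in R$ for all $n$. Since $w_n^{-1}$ contracts vertical lengths, the $w_n^{-1}$-translates of any other point of $z$ approach $R$. This has two consequences. First, special leaves are regular, so all singular leaves are generic. Second, for $g\in\Gamma'$,
$$x\text{ lies on }gz\ \Rightarrow\ x\in gw_n(\operatorname{int}\Omega)\text{ for all large }n. \tag{4}$$
In particular the flow line of such an $x$ visits $gw_n$ for all large $n$.

**Lemma (6.1).** *(a) If $z\in g\Lambda\cap g'\Lambda$, then $\theta(g)=\theta(g')$, and there are words $u,u'$ with $gu=g'u'$ and $z\in gu\Lambda$.*

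*So a special leaf $z\in g\Lambda$ has a well defined* **level** *$\theta(g)$, and a well defined coorientation transported from $I$ by $g$.*

*(b) A special leaf meeting $g\Omega$, $g\in\Gamma'$, has level at least $\theta(g)$. Equality holds only if the leaf belongs to $g\Lambda$.*

*(c) The union of the special leaves of level at most $j$ is closed in $\mathcal O$. It misses any given compact set when $j$ is sufficiently negative.*

*Proof.* (a) By (4), the flow line of a point of $z$ visits elements $gw_n$ and $g'w'_m$ at arbitrarily late times. Apply Theorem 5.1(b) in both orders.

(b) Let $x\in g\Omega$ lie on a leaf in $g'\Lambda$. Its flow line visits $g$ and later $g'w_n$, so $\theta(g')\ge\theta(g)$. In case of equality $g'w_n=gu$ for a word $u$, and the leaf lies in $gu\Lambda\subset g\Lambda$.

(c) If $x$ has level at most $j$, then (4) and Theorem 5.1(c) give $\Theta(x,s)\le j+2C$ for all $s$. This proves the second assertion, since $\Theta$ is locally bounded.

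Now let $x$ be a limit of points $x_i$ of level at most $j$. Then $\Theta(x,\cdot)$ is bounded above, so the forward ray of $x$ visits infinitely many elements. On these, $\theta$ is nondecreasing and bounded, hence eventually constant. So the ray visits $gu_n$ for a fixed $g$ and words $u_n$ of unbounded length.

The points $u_n^{-1}g^{-1}x$ lie in a fixed compact set. The leaf of $g^{-1}x$ is therefore within distance $O(\lambda^{-\operatorname{ht}u_n})$ of $u_n\Lambda\subset\Lambda$, so it belongs to $\Lambda$. Thus $x$ is special. By (4) and (b), its level is at most that of $x_i$ for large $i$. Q.E.D.

**6.2.** Let $\beta_g$ be the indicator function of $g\Lambda$ on the set of special leaves. Let $\mathcal B$ be the rational span of these functions, and $\mathcal B_j$ the span of those with $\theta(g)=j$. Then $\mathcal B=\bigoplus_j\mathcal B_j$. Put
$$\delta=1-a-b .$$
The relation $\beta_g=\beta_{ga}+\beta_{gb}$ lets us rewrite any finite combination so that all heights lie in a window $[n,n+L)$, for any large $n$.

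**Lemma (6.2).** *Let $g_1,\dots,g_r\in\Gamma'$ and let $n$ be large. Then distinct elements of the form $g_iw$, with $w$ a word and height in $[n,n+L)$, have disjoint bundles. Consequently $g\mapsto\beta_g$ induces an isomorphism*
$$\mathbb Q[\Gamma']/\mathbb Q[\Gamma']\delta\cong\mathcal B .$$

*Proof.* If the bundles of $g_iw$ and $g_lw'$ meet, then $g_iwu=g_lw'u'$ for some words $u,u'$. The heights of $g_iw$ and $g_lw'$ are congruent modulo $L$, hence equal. So $u$ and $u'$ have the same length.

If $u\ne u'$, then $g_i^{-1}g_l=wuu'^{-1}w'^{-1}$ has reduced length in $F$ greater than the length of $w$. This is impossible for large $n$. Hence $g_iw=g_lw'$. The last assertion follows because indicators of disjoint nonempty sets are linearly independent. Q.E.D.

## 7. Leading terms

**7.1.** Let $\mathcal C$ be the space of finite rational combinations of generic leaves with coefficient sum zero. We think of $y-x$ as the oriented arc from $x$ to $y$ in $T$.

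For $\mathfrak c\in\mathcal C$ and a special leaf $z$, let $\mathfrak c(z)$ be the sum of the coefficients on the positive side of $z$. By density, this function determines $\mathfrak c$. Put
$$\mathcal C^j=\{\mathfrak c:\ \mathfrak c(z)=0\text{ for all special }z\text{ of level less than }j\}.$$
For $g\in\Gamma'$ we have $(g\mathfrak c)(z)=\mathfrak c(g^{-1}z)$ and $g\,\mathcal C^j=\mathcal C^{j+\theta(g)}$.

Any two generic leaves are joined by a path of horizontal and vertical segments whose vertical segments lie on generic leaves. Subdivide at endpoints and at branch points of $T$, all of which are generic. In this way every $\mathfrak c$ becomes a combination, with nonzero coefficients, of arcs with disjoint interiors, each the image of a horizontal segment with generic ends. By Lemma 6.1(c), $\mathcal C=\bigcup_j\mathcal C^j$.

**Lemma (7.1).** *Restriction to the leaves of level $j$ gives an exact sequence*
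$$0\to\mathcal C^{j+1}\to\mathcal C^j\to\mathcal B_j\to0 .$$

We call the image of $\mathfrak c\in\mathcal C^j$ in $\mathcal B_j$ its **leading term**.

*Proof.* Write $\mathfrak c\in\mathcal C^j$ as above, and let $J$ be one of its arcs. Then $J$ contains no special leaf of level less than $j$. Its leaves of level $j$ form a compact set by Lemma 6.1(c). By (4) and Lemma 6.1(b), each of them has a neighborhood in this set which is a bundle $g\Lambda$ with $gI\subset J$. By compactness and Lemma 6.2, the set is a finite disjoint union of such bundles. The function $\mathfrak c$ is constant on each, so its restriction lies in $\mathcal B_j$.

For surjectivity, take a subarc of $I$ with generic ends which contains $\Lambda$. By Lemma 6.1(b) it lies in $\mathcal C^0$ and has leading term $\beta_1$. Translate it by $\Gamma'$. Q.E.D.

**7.2.** A subscript $\Delta$ denotes coinvariants. Let $G\subset\Gamma'$ have finite index, and let $\Delta$, $A$, $A'$ be as in 3.1. Every homomorphism $\Gamma'\to\mathbb R$ vanishes on $\Delta$.

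Put $\mathcal M=\mathbb Q[\Delta\backslash\Gamma']$. This is a free left $\mathbb Q[A]$-module and a right $\Gamma'$-module, and $\mathcal B_\Delta=\mathcal M/\mathcal M\delta$.

**Lemma (7.2).** *(a) The map $(\mathcal C^j)_\Delta\to\mathcal C_\Delta$ is injective.*

*(b) Nonzero elements of $\mathbb Q[A']$, and elements $h-1$ with $1\ne h\in A$, act injectively on $\mathcal B_\Delta$.*

*(c) A nonzero element of $\mathcal M\delta$ involves two heights differing by at least $L$.*

*Proof.* (a) Looking at terms of lowest height, we see that right multiplication by $\delta$ is injective on $\mathbb Q[\Gamma']$ and on $\mathcal M$. By Lemma 6.2, $H_1(\Delta,\mathcal B)=0$, so $H_1(\Delta,\mathcal B_i)=0$ for all $i$. Lemma 7.1 and passage to a direct limit give $H_1(\Delta,\mathcal C/\mathcal C^j)=0$. This implies (a).

(b) Let $r$ be one of the elements in question. There is a homomorphism $\nu:\Gamma'\to\mathbb R$ which vanishes on the support of $r$ but not on both $a$ and $b$. In the first case take $\nu=\operatorname{ht}$. In the second take a nonzero combination of $\xi_1,\xi_2$ vanishing on $h$.

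The module $\mathcal M/r\mathcal M$ is graded by $\nu$. The numbers $0,\nu(a),\nu(b)$ are not all equal, so one of them is a strict maximum or a strict minimum. The corresponding term of $\delta$ acts bijectively. Hence $\delta$ is injective on $\mathcal M/r\mathcal M$.

If now $rx=y\delta$, it follows that $y=ry'$ for some $y'$. As $r$ is injective on $\mathcal M$, we get $x=y'\delta$.

(c) Let $y\ne0$. The part of $y$ of lowest height survives in $y\delta$. So does its part of greatest height multiplied by $-(a+b)$, because the grading by $\xi_1$ shows that $a+b$ is injective on $\mathcal M$. Q.E.D.

**7.3.** Call a descending sequence $K_1\supset K_2\supset\cdots$ of finite index subgroups of $\Gamma$ a **dormant chain** if every element of $K=\bigcap K_i$ is dormant in $K_i$ for all large $i$. The groups $\Delta_i=\Delta(K_i)$ then descend, and their intersection is $K$. In particular $K\subset\Pi$.

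For a subgroup $U\subset\Gamma$ and a generic leaf $x$, the rule $\gamma\mapsto\gamma x-x$ defines a map $H_1(U,\mathbb Q)\to\mathcal C_U$. This is the connecting map of the sequence
$$0\to\mathcal C\to\mathbb Q[\text{generic leaves}]\to\mathbb Q\to0 . \tag{5}$$
It does not depend on $x$, and it is equivariant for the normalizer of $U$.

**Theorem (7.3) (Vanishing of leading terms).** *Let $(K_i)$ be a dormant chain in $\Gamma'$, and let $\kappa\in K$. If $\mathfrak c\in\mathcal C^j$ represents the class of $\kappa$ in $\mathcal C_K$, then its leading term vanishes in $(\mathcal B_j)_K$. Consequently, the class of $\kappa$ has a representative in $\mathcal C^j$ for every $j$.*

*Proof.* Represent the leading term by $y\in\mathbb Q[\Gamma']$ with heights in a window $[n,n+L)$. Let $i$ be large. Since $\kappa$ is dormant in $K_i$, the class of $\mathfrak c$ in $\mathcal C_{\Delta_i}$ is annihilated by a product of factors of the two kinds in Lemma 7.2(b).

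Multiply each factor by a group element so that the minimum of $\theta$ on its support is zero. We can do this keeping it of the same kind, up to sign. Its part of $\theta$-degree zero is then again of one of the two kinds, up to sign.

By Lemma 7.2(a), the product of these degree zero parts annihilates $y$ in $\mathcal B_{\Delta_i}$. By (b), $y=0$ in $\mathcal B_{\Delta_i}$. By (c), $y=0$ in $\mathbb Q[\Delta_i\backslash\Gamma']$.

The support of $y$ is finite and $\bigcap\Delta_i=K$. So $y=0$ in $\mathbb Q[K\backslash\Gamma']$, which proves the first assertion. The second follows by induction on $j$, using Lemma 7.1. Q.E.D.

## 8. Non-existence of dormant subgroups

Chapters 5–7 can be repeated with the foliations interchanged and $\operatorname{ht}$ replaced by $-\operatorname{ht}$. This gives a finite index subgroup $\Gamma''$ in place of $\Gamma'$, and a notion of generic horizontal leaf. The meaning of "dormant" does not change.

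Fix a finite index normal subgroup $\Gamma_0$ of $\Gamma$ contained in $\Gamma'\cap\Gamma''$. The surface $S$ has finitely many boundary components. By Theorem 1.1(c) we may therefore assume that every nontrivial peripheral element of $\Pi\cap\Gamma_0$ has infinite order in $H_1(\Gamma_0,\mathbb Z)$.

**Theorem (8.1).** *Every dormant chain in $\Gamma_0$ has trivial intersection.*

Let $(K_i)$ be such a chain, with intersection $K$. We begin with two lemmas.

**Lemma (8.2).** *Let $x,x'$ be generic vertical leaves. The horizontal segments joining some $\kappa x$, $\kappa\in K$, to $x'$ have bounded length. The same holds with the foliations interchanged.*

*Proof.* Suppose that segments $\tau_i$ from $\kappa_ix$ to $x'$ have lengths tending to infinity. By 5.1 we can write $\tau_i=g_i\sigma_i$ with $g_i\in\Gamma$, where $\sigma_i$ has length in $[\rho,\lambda\rho)$ and crosses $R$. Then $\sigma_i\subset\Omega$ and $\operatorname{ht}g_i\to-\infty$.

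Pass to a subsequence in which the $g_i$ have distinct heights and lie in one coset $g\Gamma'$. Translate the leaves and segments by $g^{-1}$, and conjugate the chain accordingly. This is allowed because $\Gamma_0$ is normal and genericity is $\Gamma$-invariant. So we may assume that $g_i\in\Gamma'$.

By Lemma 6.1(b), the element $x'-\kappa_ix$ lies in $\mathcal C^{\theta(g_i)}$ and has leading term $\pm\beta_{g_i}$. The difference of two such elements,
$$\kappa_2x-\kappa_1x,$$
represents the class of $\kappa_2\kappa_1^{-1}$ in $\mathcal C_K$. At level $\min(\theta(g_1),\theta(g_2))$ its leading term is $\pm\beta_{g_1}$, or $\pm\beta_{g_2}$, or $\pm\beta_{g_1}\pm\beta_{g_2}$.

By Lemma 6.2, the rule $\beta_g\mapsto2^{-\operatorname{ht}(g)/L}$ defines a linear map $\mathcal B_K\to\mathbb R$. It is nonzero on each of these elements, since $\operatorname{ht}g_1\ne\operatorname{ht}g_2$. This contradicts Theorem 7.3. Q.E.D.

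**Lemma (8.3).** *If $J,J'$ are arcs in $T$, then $\kappa J\cap J'$ contains a nondegenerate arc for only finitely many $\kappa\in K$.*

*Proof.* Covering the arcs by finitely many smaller ones, we may assume that $J,J'$ are images of horizontal segments $\sigma,\sigma'$ on generic horizontal leaves. If the intersection is nondegenerate, some regular vertical leaf crosses both $\kappa\sigma$ and $\sigma'$. By the second assertion of Lemma 8.2, the vertical segment between the two crossings has bounded length. So $\kappa\sigma$ meets a fixed compact set. Since $\Pi$ acts properly on $\mathcal O$, this happens for only finitely many $\kappa$. Q.E.D.

*Proof of Theorem 8.1.* Let $\mathfrak c\in\mathcal C$ represent the class of an element of $K$. We show that this class is zero.

A special leaf is not a branch point of $T$, nor an endpoint of an arc with generic ends. So two such arcs through a special leaf overlap in a nondegenerate arc. By Lemma 8.3, for each special $z$ the sum
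$$\mathfrak c'\longmapsto\sum_{\kappa\in K}\mathfrak c'(\kappa^{-1}z)$$
is finite and defines a linear form on $\mathcal C_K$. Since $\theta$ vanishes on $K$, this form vanishes on $\mathcal C^j$ as soon as $j$ exceeds the level of $z$. Theorem 7.3 now gives
$$\sum_{\kappa\in K}\mathfrak c(\kappa^{-1}z)=0\qquad\text{for every special }z. \tag{6}$$

Let $Y$ be a finite union of arcs with generic ends which supports $\mathfrak c$. Let $K_Y$ be the finite set of $\kappa\in K$ for which $\kappa Y\cap Y$ contains a nondegenerate arc. For special $z\in Y$ put
$$n(z)=\#\{\kappa\in K:\kappa z\in Y\}=\sum_{\kappa\in K_Y}1_{\kappa^{-1}Y}(z)\ \ge 1 .$$
This number depends only on the $K$-orbit of $z$.

Viewed as a space of functions on special leaves, $\mathcal C$ is stable under multiplication by indicators of arcs with generic ends. So the functions
$$\mathfrak c_\kappa=\frac{1_{\kappa^{-1}Y}}{n}\,\mathfrak c,\qquad\kappa\in K_Y,$$
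belong to $\mathcal C$, and their sum is $\mathfrak c$. On the other hand $\sum\kappa\mathfrak c_\kappa$ vanishes outside $Y$, and for special $z\in Y$ we have
$$\sum_{\kappa\in K_Y}(\kappa\mathfrak c_\kappa)(z)=\frac1{n(z)}\sum_{\kappa\in K}\mathfrak c(\kappa^{-1}z)=0$$
by (6). Therefore $\mathfrak c=0$ in $\mathcal C_K$, and the map $H_1(K,\mathbb Q)\to\mathcal C_K$ is zero.

Since $K\subset\Delta(\Gamma_0)$, the group $K$ has no nontrivial peripheral elements. So it acts freely on $T$, and (5) shows that the same map is injective. Thus $H_1(K,\mathbb Q)=0$. But $K$ is a subgroup of the fundamental group of an orientable surface of negative Euler characteristic. It is free or a closed orientable surface group, and so $K=1$. Q.E.D.

## 9. Stationary towers

We now prove the two results stated in the introduction.

*Proof of Theorem 9.1.* Let $N_0$ be the covering corresponding to $\Gamma_0$, and let $G_1\subset\Gamma_0$ be the group of $N_1$. Enumerate the nontrivial elements of $\Gamma_0$ as $\gamma_1,\gamma_2,\dots$. Let $P_i$ be the union of $P$ and the first $i$ primes.

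Suppose $G_i$ has been constructed. Its elements which are conjugate in $\Gamma_0$ to one of $\gamma_1,\dots,\gamma_i$ fall into finitely many $G_i$-conjugacy classes. Apply Theorem 3.2 successively to those classes which are not dormant in $G_i$. We obtain a $P_i$-neutral subgroup $G_{i+1}\subset G_i$ missing all of them.

Refine the chain $(G_i)$ into its cyclic steps. By Chapter 2, the resulting tower satisfies (i) and (ii). It remains to prove that it is exhaustive.

Suppose some $\gamma\ne1$ has a $\Gamma_0$-conjugate in every $G_i$. The cosets $G_ix\subset\Gamma_0$ with $x\gamma x^{-1}\in G_i$ form an inverse system of finite nonempty sets. Choose a compatible sequence $G_ix_i$ and put $K_i=x_i^{-1}G_ix_i$. These groups descend, and their intersection $K$ contains $\gamma$.

Let $\gamma_l\in K$ and $i\ge l$. The element $x_{i+1}\gamma_lx_{i+1}^{-1}$ lies in $G_{i+1}$. By the construction of $G_{i+1}$ it must be dormant in $G_i$. Hence $\gamma_l$ is dormant in $x_{i+1}^{-1}G_ix_{i+1}=K_i$.

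So $(K_i)$ is a dormant chain in $\Gamma_0$ with nontrivial intersection. This contradicts Theorem 8.1. Q.E.D.

*Proof of Corollary 9.2.* The assertions on $b_1$ and on torsion are contained in (i) and (ii).

For each nontrivial complex character $\psi$ of the deck group of $N_{i+1}\to N_i$, part (i) gives $H_*(N_i,\psi)=0$. By duality $H_*(N_i,\partial N_i;\psi)=0$, so $H_0(\partial N_i,\psi)=0$. This says that every boundary torus has connected preimage.

Finally, the manifolds are aspherical. A homomorphism of finitely generated groups which is bijective on $H_1(\cdot,\mathbb F_p)$ and surjective on $H_2(\cdot,\mathbb F_p)$ induces an isomorphism of pro-$p$ completions, by Stallings' theorem [St]. Q.E.D.

**Remark 9.3.** Hyperbolicity cannot be dropped. Let $\Sigma$ be a closed orientable surface of genus at least 2. A finite index subgroup $G\subset\pi_1(\Sigma)\times\mathbb Z$, with projection $\bar G\subset\pi_1(\Sigma)$, has $b_1(G)=b_1(\bar G)+1$. If $b_1$ is bounded along a tower, the projections stabilize. Their commutator subgroup then lies in every group of the tower, which is therefore not exhaustive.

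**Remark 9.4.** Two questions are left open. The first is whether one can take $N_0=M$. That would exhaust every hyperbolic rational homology sphere by rational homology spheres. The second is whether bounded Betti numbers can always be achieved by a tower of regular coverings.
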